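\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\def\qed{\unskip\nobreak\hfill$\Box$\medskip}
\def\Ex{{\mathbb E}}

\begin{document}

\title{Removing long cycles without regularity,\\ also when most of their sides are sparse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A removal lemma is proved for partite cycles of length at least six, in which we may delete an
$\varepsilon$-fraction of the pairs on four sides but only a $\rho$-fraction on the other sides.
The bound is quasipolynomial in $\rho$ and triply exponential in a power of $1/\varepsilon$.
If six consecutive sides have the allowance $\varepsilon$, then the bound is linear in each of the
other allowances. No pseudorandomness is assumed.

The proof uses entropy and an idea from communication complexity in place of Szemer\'edi's
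regularity lemma. Applications to odd cycles and to equations in finite groups are given.
\end{abstract}

\section{The removal problem}

All sets are finite and logarithms are to the base 2. The {\it density} $d(T)$ of a subset $T$ of a
ground set $S$ is $|T|/|S|$, and $\Ex f$ is the average of a function $f$ on $S$.
An $\ell$-{\it system} consists of nonempty sets $V_0,\dots,V_{\ell-1}$ and {\it sides}
$E_i\subset V_i\times V_{i+1}$, with indices taken modulo $\ell$. A sequence
$(x_0,\dots,x_{\ell-1})$ is a {\it cycle} if $(x_i,x_{i+1})\in E_i$ for every $i$. {\it Paths} are
defined in the same way. We write $t$ for the density of the cycles in $\prod V_i$.
The system is {\it removable with allowances} $\varepsilon_0,\dots,\varepsilon_{\ell-1}$ if all its
cycles can be destroyed by deleting at most $\varepsilon_i|V_i||V_{i+1}|$ pairs from each $E_i$.

The Removal Lemma originates with Ruzsa and Szemer\'edi~\cite{RS}, see also Erd\H os, Frankl and
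R\"odl~\cite{EFR} and the survey~\cite{CF}. For cycles it says that a system is removable as soon as
$t\le\delta$, where $\delta>0$ depends only on $\ell$ and on the smallest allowance $\rho$.
F\"uredi~\cite{Fur} deduced Simonovits' stability theorem from an inequality for clique-free graphs,
valid for all $n$, together with the following form of the lemma.
\begin{quote}
$(*)$ \ Given a graph $F$ and $\alpha>0$, an $F$-free graph on $n>n_1(F,\alpha)$ vertices loses all
homomorphic images of $F$ after the deletion of fewer than $\alpha n^2$ suitable edges.
\end{quote}
This is the only step of his argument which requires $n$ to be large.

The size of the constants in the Removal Lemma is a central open problem. The best general estimate
is due to Fox~\cite{Fox}, and in it $1/\delta$ is a tower of height $O(\log(1/\rho))$.
Behrend's construction shows that no polynomial bound is possible, see~\cite{RS} and
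Alon~\cite{Alon}. Polynomial bounds are known for arithmetic cycles in ${\mathbb F}_p^n$ (Fox and
Lov\'asz~\cite{FL}, Fox, Lov\'asz and Sauermann~\cite{FLS}), and also when the odd cycle to be
counted is longer than the one to be removed (Gishboliner, Shapira and Wigderson~\cite{GSW}).
Versions for sparse graphs usually need a pseudorandom host graph, see~\cite{CF}, or a bound on the
number of 4-cycles, as in Conlon, Fox, Sudakov and Zhao~\cite{CFSZ}.

Our purpose is to show that for $\ell\ge6$ only a few sides need a generous allowance. The other
allowances can be tiny at a quasipolynomial, or even linear, price, and no tower occurs anywhere.
The method does not reach $\ell\le5$. In particular, we obtain nothing new for the triangle or the
pentagon.

\section{How to destroy all cycles of a system}

For $0<\rho\le\varepsilon\le1/2$ put $J:=\lceil2^{25}\varepsilon^{-16}\rceil$ and define
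$\delta_\ell(\varepsilon,\rho)$ by
$$ \log\frac1{\delta_\ell(\varepsilon,\rho)}:=\Bigl(2^{18}\,\ell\,\log\frac1\rho\Bigr)^{3^J}. $$

\begin{theorem}\label{th1}
Let $3\le b\le\ell-3$. Give the allowance $\varepsilon$ to the four sides which meet $V_0$ or $V_b$,
and the allowance $\rho$ to the other sides. Then every $\ell$-system with
$t\le\delta_\ell(\varepsilon,\rho)$ is removable.
\end{theorem}

\begin{theorem}\label{th2}
Let $\ell\ge7$ and $\varepsilon_0=\dots=\varepsilon_5=\varepsilon\le1/2$, and let
$\varepsilon_6,\dots,\varepsilon_{\ell-1}\in(0,1]$ be arbitrary. Put
$\delta:=\delta_6(\varepsilon^8/400,\,\varepsilon^8/400)$. Then every $\ell$-system with
$$ t\le(\delta/2)^\ell\,\varepsilon_0\varepsilon_1\cdots\varepsilon_{\ell-1} $$
is removable with these allowances.
\end{theorem}

In Theorem~\ref{th2} one can take $\varepsilon_i=\varepsilon\, d(E_i)$ for $i\ge6$. Then $t$ is
compared with a constant times $\prod_{i\ge6}d(E_i)$, the natural order of magnitude, and each of
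these sides loses only an $\varepsilon$-fraction of its own edges, however sparse it is.

\begin{coro}[Equations in groups]\label{co1}
Let $\Gamma$ be a group of order $n$, let $A_0,\dots,A_{\ell-1}\subset\Gamma$, and suppose that
$a_0a_1\cdots a_{\ell-1}=1$ has $tn^{\ell-1}$ solutions with $a_i\in A_i$. If $t$ and the allowances
$\varepsilon_i$ are as in Theorem~\ref{th1} or Theorem~\ref{th2}, then all solutions can be destroyed
by deleting at most $\ell\varepsilon_in$ elements from each $A_i$.
\end{coro}
To see this, follow Kr\'al', Serra and Vena~\cite{KSV} and take $V_i=\Gamma$ and
$E_i=\{(g,ga):g\in\Gamma,\ a\in A_i\}$. This system has cycle density $t$. Destroy its cycles, and
delete $a$ from $A_i$ if at least $n/\ell$ of the pairs $(g,ga)$ were deleted from $E_i$. A solution
gives $n$ cycles no two of which share a pair on any side, so it loses one of its elements. \qed

Corollary~\ref{co1} is a quantitative form of the arithmetic removal lemma of Green~\cite{Green}.
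The special case $\rho=\varepsilon$ of Theorem~\ref{th1} also gives a bound in $(*)$.

\begin{coro}\label{co2}
Let $\ell\ge7$ be odd, and suppose that $F$ contains $C_\ell$ and has a homomorphism to $C_\ell$.
Then $(*)$ holds with $\log\log\log n_1=O_F(\alpha^{-16})$ for $0<\alpha<1$.
\end{coro}
For an $F$-free graph $G$ on $n$ vertices let every $V_i$ be $V(G)$, and let every $E_i$ consist of
the ordered adjacent pairs. Put $f=|V(F)|$. By $\ell$ applications of Jensen's inequality, the blow-up
of $C_\ell$ with classes of size $f$ has at least $t^{f^\ell}n^{f\ell}$ homomorphisms to $G$. None of
them is injective, so $t^{f^\ell}\le(f\ell)^2/n$. Hence Theorem~\ref{th1} applies with
$\varepsilon=\rho=\alpha/(2\ell)$ once $n>(f\ell)^2\delta_\ell(\varepsilon,\varepsilon)^{-f^\ell}$.
The remaining graph has no closed walk of length $\ell$, and so no homomorphic image of $F$. \qed

The plan of the proof of Theorem~\ref{th1} is as follows. The classes $V_0$ and $V_b$ cut the system
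into two arcs. If there are few cycles, then $V_0\times V_b$ splits into two simple sets, each
containing the ends of very few paths of one of the arcs (Section~\ref{s3}). On the other hand, in a
system which is not removable one of the two sets must contain the ends of many such paths
(Section~\ref{s4}).

\section{Separating two families of rectangles}\label{s3}

A {\it rectangle} in $X\times Y$ is a set $A\times B$. The next lemma is a weighted, approximate
version of the halving argument of Aho, Ullman and Yannakakis~\cite{AUY}. For a related result on
product distributions see Harsha, Jain and Radhakrishnan~\cite{HJR}.

\begin{lemma}\label{le:sep}
For $i=1,2$ let $(A_u\times B_u:u\in U_i)$ be rectangles in $X\times Y$ with weights $w(u)\ge0$, where
$w(U_i)\le1$. Let $K_i(x,y)$ be the total weight of those $u\in U_i$ whose rectangle contains $(x,y)$.
Suppose that $q\ge6$ is an integer and $\Ex K_1K_2\le2^{-42q^2}$. Then $X\times Y$ has a partition
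$\Omega_1\cup\Omega_2$ such that each $\Omega_i$ is a disjoint union of at most $2^{20q^2}$
rectangles and
$$ \Ex K_i1_{\Omega_i}\le2^{-q}. $$
\end{lemma}

\noindent{\bf Proof.}\quad
Put $\eta=2^{-2q}$, $N=2^{20q^2}$ and $\zeta=\eta/N$. Call $(u,v)\in U_1\times U_2$
{\it $X$-separated} if $|A_u\cap A_v|\le\zeta|X|$, and {\it $Y$-separated} if
$|B_u\cap B_v|\le\zeta|Y|$. Give this pair the weight $w(u)w(v)$. The pairs separated in neither way
have total weight at most
\begin{equation}\label{eq:bad}
 \zeta^{-2}\,\Ex K_1K_2\le2^{-2q^2+4q}\le\eta^2/9.
\end{equation}

We build a rooted tree. Each node carries a rectangle $A\times B$ and two sets $W_i\subset U_i$.
The root carries $X\times Y$, $U_1$ and $U_2$. A node with $w(W_i)\le\eta$ for some $i$ is a leaf, and
its rectangle is put into $\Omega_i$ for one such $i$.

Consider any other node. By (\ref{eq:bad}), at least $8/9$ of the weight of $W_1\times W_2$ is on
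separated pairs. Suppose that at least $4/9$ of it is on $X$-separated pairs; otherwise exchange the
roles of $X$ and $Y$. Call $v\in W_2$ {\it good} if the elements of $W_1$ which are $X$-separated from
$v$ have weight at least $w(W_1)/4$. Since $\frac14+\frac34\cdot\frac14<\frac49$, the good elements
have weight at least $w(W_2)/4$.

Start with $A^*=A$. As long as some good $v$ has $|A_v\cap A^*|>\eta|A|$, create a child with the
rectangle $(A_v\cap A^*)\times B$ and remove $A_v$ from $A^*$. This child keeps $W_2$, and it
{\it discards} from $W_1$ the elements $X$-separated from $v$. If $A^*\ne\emptyset$ at the end, create
one more child with the rectangle $A^*\times B$. It keeps $W_1$ and discards the good elements of $W_2$.

The rectangles of the children partition $A\times B$, and there are at most $1/\eta$ children. In each
of them the product $w(W_1)w(W_2)$ is at most $3/4$ times its value in the parent. As
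$(3/4)^{10q}<\eta^2$, the depth is at most $10q$. So there are at most $\eta^{-10q}=N$ leaves, and at
most $N$ nodes on each level.

It remains to estimate $\Ex K_i1_{\Omega_i}$. The elements which survive in the leaves contribute at
most $\eta$. The contribution of a discarded element is counted on the whole rectangle of the child
which discards it. The elements of $W_1$ discarded by one child contribute at most $\zeta$, which is
at most $\eta$ for a level. The elements of $W_2$ discarded by one child contribute at most $\eta$
times the density of the parent's rectangle, again at most $\eta$ for a level. The total is at most
$(10q+1)\eta\le2^{-q}$. \qed

\section{Paths ending in a union of few rectangles}\label{s4}

Let $H$ and $I$ denote entropy and mutual information. For a random element $X$ of a ground set $S$
define the {\it deficits} $D(X):=\log|S|-H(X)$ and $D(X\,|\,Z):=\log|S|-H(X\,|\,Z)$. The ground set of
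a tuple is the product of the ground sets. Deficits are nonnegative and satisfy the chain rule. If no
value of $X$ has probability above $c/|S|$, then $D(X)\le\log c$. If $X_{\mathcal A}$ is $X$
conditioned on an event ${\mathcal A}$ of probability $p>0$, then
$H(X)\le1+pH(X_{\mathcal A})+(1-p)\log|S|$, that is,
\begin{equation}\label{eq:cond}
 p\,D(X_{\mathcal A})\le D(X)+1.
\end{equation}
In particular, for every nonempty $T\subset S$,
\begin{equation}\label{eq:set}
 \Pr(X\in T)\,\log\frac1{d(T)}\le D(X)+1.
\end{equation}

Call a cyclic sequence $(Z_0,\dots,Z_{r-1})$ of random variables {\it maximal} if it has the largest
entropy among the sequences with the same distributions of the consecutive pairs $(Z_i,Z_{i+1})$.
By compactness every sequence can be replaced by a maximal one with the same pair distributions.

\begin{lemma}\label{le:diag}
If $(Z_0,\dots,Z_{r-1})$ is maximal and $i,i+1,j,j+1$ are distinct modulo $r$, then
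$$ D(Z_i,Z_j)+D(Z_{i+1},Z_{j+1})\le D(Z_i,Z_{i+1})+D(Z_j,Z_{j+1}). $$
\end{lemma}

\noindent{\bf Proof.}\quad
Given two nonconsecutive variables, the two arcs between them are conditionally independent.
Otherwise, sampling the arcs independently from their conditional distributions would increase the
entropy and keep the distribution of every consecutive pair. Write $a,b,c,e$ for
$Z_i,Z_{i+1},Z_j,Z_{j+1}$. We get
\begin{align*}
 H(abce)+H(ac)&=H(abc)+H(ace),\\
 H(abce)+H(be)&=H(abe)+H(bce).
\end{align*}
By submodularity $H(abc)+H(abe)\ge H(abce)+H(ab)$ and $H(ace)+H(bce)\ge H(abce)+H(ce)$.
Thus $H(ac)+H(be)\ge H(ab)+H(ce)$, which is the claim. \qed

Now let $m\ge3$ and consider sides $E_i\subset V_i\times V_{i+1}$ for $0\le i<m$. Put
$W:=V_1\times\dots\times V_{m-2}$. For $x\in V_0$ and $z\in V_{m-1}$ let $k(x,z)$ be the density of
those $y\in W$ for which $(x,y,z)$ is a path. The point of the next lemma is that its conclusion does
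not involve $N$.

\begin{lemma}\label{le:path}
Let $s,L,\Lambda\ge1$, let $\Omega\subset V_0\times V_m$ be a disjoint union of at most $N$ rectangles,
and put $M:=m(\Lambda+1+\log N)$. Suppose that there is a random path $(X_0,\dots,X_m)$ with
$(X_0,X_m)\in\Omega$ such that $D(X_i,X_{i+1})\le\Lambda+1$ for every $i$ and
$$ D(X_0,X_1)\le L+1,\qquad D(X_{m-1},X_m)\le L+1,\qquad D(X_0,X_m)\le4L+2. $$
Suppose also that the pairs $(x,z)$ with $2^{-8M}\le k(x,z)<2^{-s}$ have density at most $2^{-16L-24}$.
Then the paths with ends in $\Omega$ have density at least $2^{-6s-10L-8}$ in
$V_0\times\dots\times V_m$.
\end{lemma}

\noindent{\bf Proof.}\quad
Let $R$ be the rectangle of $\Omega$ which contains $(X_0,X_m)$. We have
\begin{equation}\label{eq:R}
 H(R\,|\,X_m)+H(X_0\,|\,R)\ge H(X_0,R\,|\,X_m)=H(X_0\,|\,X_m)\ge\log|V_0|-4L-2.
\end{equation}
Consider the cyclic sequence $(X_0,\dots,X_m,R)$. Another sequence with the same pair distributions is
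obtained by drawing first $R$, then $X_0$ given $R$, and then each $X_{i+1}$ given only $(X_i,R)$.
Its entropy is
\begin{align*}
 H(X_0,R)+\sum_{i<m}H(X_{i+1}\,|\,X_i,R)
 &\ge H(X_0)+\sum_{i<m}\bigl(H(X_{i+1}\,|\,X_i)-\log N\bigr)\\
 &\ge\sum_{i\le m}\log|V_i|-M.
\end{align*}

Replace $(X_0,\dots,X_m,R)$ by a maximal sequence with these pair distributions, and keep the
notation. The left hand side of (\ref{eq:R}) is unchanged. We still have a path. The vertices $X_0$
and $X_m$ lie in the two factors of $R$, so $(X_0,X_m)\in R$, and the ends of the path determine $R$.
Consequently
$$ D(X_1,\dots,X_{m-2}\,|\,X_0,X_{m-1})\le D(X_0,\dots,X_m)\le M. $$
The left hand side is at least the expectation of $\log(1/k(X_0,X_{m-1}))$. By Markov's inequality,
$k(X_0,X_{m-1})<2^{-8M}$ has probability at most $1/8$.

Since $m\ge3$, Lemma~\ref{le:diag} gives $D(X_0,X_{m-1})\le2L+2$. By (\ref{eq:set}), the event
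$2^{-8M}\le k(X_0,X_{m-1})<2^{-s}$ has probability at most $(2L+3)/(16L+24)=1/8$. We conclude that
\begin{equation}\label{eq:rich}
 \Pr\bigl(k(X_0,X_{m-1})\ge2^{-s}\bigr)\ge3/4.
\end{equation}

Next we draw a new interior $Y\in W$, given $(X_0,X_{m-1},X_m,R)$. If $k(X_0,X_{m-1})\ge2^{-s}$, let
$Y$ be uniform among the elements which complete a path from $X_0$ to $X_{m-1}$. Otherwise let $Y$ be
uniform in $W$. Then $D(Y\,|\,X_0,X_{m-1},X_m,R)\le s$, and hence
\begin{equation}\label{eq:Y}
 D(Y,X_{m-1},X_m)\le s+L+1,\qquad I(Y;X_0,X_m,R)\le s.
\end{equation}
Finally, given $(Y,X_{m-1},X_m)$, draw $R'$ from the conditional distribution of $R$ given $(Y,X_m)$.
Then draw $X_0'$ from the conditional distribution of $X_0$ given $Y$ and given that $R$ takes the
value $R'$. Thus $(Y,R',X_m)$ is distributed as $(Y,R,X_m)$, and $(X_0',Y,R')$ is distributed as
$(X_0,Y,R)$.

It follows that $(X_0',X_m)\in R'\subset\Omega$, so this pair determines $R'$. Using (\ref{eq:Y}) and
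(\ref{eq:R}) we obtain
\begin{align*}
 H(X_0'\,|\,Y,X_{m-1},X_m)&=H(R\,|\,Y,X_m)+H(X_0\,|\,Y,R)\\
 &\ge H(R\,|\,X_m)+H(X_0\,|\,R)-2s\ \ge\ \log|V_0|-4L-2-2s.
\end{align*}
Therefore $P:=(X_0',Y,X_{m-1},X_m)$ has $D(P)\le3s+5L+3$. By (\ref{eq:rich}), each of $(X_0',Y)$ and
$(Y,X_{m-1},X_m)$ is a path with probability at least $3/4$. So with probability at least $1/2$ the
sequence $P$ is a path with ends in $\Omega$. Now (\ref{eq:set}) gives the lemma. \qed

\section{Proofs of the removal theorems}

Both proofs begin with the same packing argument. Suppose that a system is not removable with the
allowances $\varepsilon_i$. Give each pair of $E_i$ the capacity $1/(\varepsilon_i|V_i||V_{i+1}|)$, and
take a fractional packing of cycles of maximum total weight. Every cycle contains a saturated pair.
If the total weight were at most 1, then $E_i$ would have at most $\varepsilon_i|V_i||V_{i+1}|$
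saturated pairs, and the system would be removable. So the weight exceeds 1. After normalizing we get
a random cycle $(X_0,\dots,X_{\ell-1})$ such that, for all $i,x,y$,
\begin{equation}\label{eq:flat}
 \Pr(X_i=x,\ X_{i+1}=y)\le\frac1{\varepsilon_i|V_i||V_{i+1}|}.
\end{equation}
We may assume that this cyclic sequence is maximal. Put $L:=\log(1/\varepsilon)$.

\medskip
\noindent{\bf Proof of Theorem~\ref{th1}.}\quad
Suppose that $t\le\delta_\ell(\varepsilon,\rho)$ but the system is not removable, and take the random
cycle above. Lemma~\ref{le:diag}, applied to the sides $E_0$ and $E_b$, gives $D(X_0,X_b)\le2L$.

Each of the arcs $V_0,\dots,V_b$ and $V_b,\dots,V_\ell$ has at least three sides. Let $k_1$ and $k_2$
be their functions $k$ from Section~\ref{s4}. Put $\Lambda:=\log(1/\rho)$,
$s_0:=\lceil2^{17}\ell\Lambda\rceil$ and $s_{j+1}:=s_j^3$. For a fixed $i$ the sets
$$ T_{i,j}:=\{2^{-s_{j+1}}\le k_i<2^{-s_j}\},\qquad 0\le j<J, $$
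are pairwise disjoint. Hence some $j<J$ satisfies
$$ d(T_{1,j})+d(T_{2,j})\le2/J\le2^{-16L-24}. $$
Fix such a $j$, and write $s:=s_j$ and $q:=25s$.

Let $U_i$ be the set of paths through the interior classes of the $i$th arc. The weight of such a path
is the reciprocal of the product of the sizes of these classes. Its rectangle is the set of those
pairs in $V_0\times V_b$ which extend it to a path along the whole arc. In the notation of
Lemma~\ref{le:sep},
$$ \Ex K_1K_2=t\le2^{-s_J}\le2^{-s^3}\le2^{-42q^2}. $$
That lemma gives a partition $\Omega_1\cup\Omega_2$ of $V_0\times V_b$ with
$\Ex K_i1_{\Omega_i}\le2^{-25s}$, where each part consists of at most $N:=2^{12500s^2}$ rectangles.

Choose $i$ with $\Pr((X_0,X_b)\in\Omega_i)\ge1/2$, and condition the random cycle on this event. The
bounds (\ref{eq:flat}) are at most doubled, and (\ref{eq:cond}) shows that now $D(X_0,X_b)\le4L+2$.
The first and the last side of the $i$th arc have the allowance $\varepsilon$. So the part of the cycle
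on this arc is a random path as required in Lemma~\ref{le:path}. Moreover
$$ 8M\le8\ell(\Lambda+1+12500s^2)\le2^{17}\ell s^2\le s_{j+1}, $$
so the last hypothesis of that lemma holds by the choice of $j$. We get
$$ \Ex K_i1_{\Omega_i}\ge2^{-6s-10L-8}\ge2^{-24s}, $$
a contradiction. \qed

\noindent{\bf Proof of Theorem~\ref{th2}.}\quad
Suppose that the system is not removable, and take the random cycle above. Lemma~\ref{le:diag},
applied to $E_0$ and $E_5$, gives $D(X_0,X_5)\le2L$. For $x\in V_0$ and $z\in V_5$ let $K(x,z)$ be the
density of those $y\in V_1\times\dots\times V_4$ for which $(x,y,z)$ is a path. We claim that
\begin{equation}\label{eq:half}
 \Pr\bigl(K(X_0,X_5)\ge\delta\bigr)\ge1/2.
\end{equation}

Put $c:=2^{8L+4}=16\varepsilon^{-8}$. Call a pair of $V_0\times V_5$ {\it heavy} if $(X_0,X_5)$ equals
it with probability above $c/(|V_0||V_5|)$. The heavy pairs have density at most $1/c$, so by
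(\ref{eq:set}) their total probability is at most $1/4$. Let $Q$ be the set of the pairs which are not
heavy and have $K<\delta$. If (\ref{eq:half}) fails, then $\Pr((X_0,X_5)\in Q)\ge1/4$. The sides
$E_0,\dots,E_4$, closed up by $Q$, form a 6-system of cycle density at most $\delta$. By
Theorem~\ref{th1} it is removable with all allowances equal to $\varepsilon^8/400=1/(25c)$. But
$(X_0,\dots,X_5)$ uses a deleted pair with probability at most $6/25<1/4$, so some cycle of the
6-system survives. This contradiction proves (\ref{eq:half}).

Condition on the event in (\ref{eq:half}). Then $D(X_i,X_{i+1})\le\log(2/\varepsilon_i)$ for every $i$.
Put $s:=\log(1/\delta)$. Given $X_5,\dots,X_\ell$, where $X_\ell=X_0$, let $Y$ be the interior of a
uniformly chosen path from $X_0$ to $X_5$. Then $D(Y\,|\,X_5,\dots,X_\ell)\le s$. Hence $D(Y)\le s$ and
$$ D(X_i,X_{i+1}\,|\,Y)\le s+\log(2/\varepsilon_i)\qquad(5\le i<\ell). $$
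Now draw $Y$, then $X_5$ given $Y$, and then each $X_{i+1}$ given only $(X_i,Y)$, for $5\le i<\ell$.
Every triple $(Y,X_i,X_{i+1})$ keeps its distribution, so the result is always a cycle. Its deficit is
therefore at least $\log(1/t)$, and the chain rule gives
$$ \log\frac1t\le s+\sum_{i=5}^{\ell-1}\Bigl(s+\log\frac2{\varepsilon_i}\Bigr). $$
Thus $t>(\delta/2)^\ell\varepsilon_0\cdots\varepsilon_{\ell-1}$, and the theorem follows. \qed

The length six is needed in Lemma~\ref{le:path}, where the first and the last side of an arc must be
disjoint. The dependence on $\varepsilon$ in both theorems is still very far from the quasipolynomial
lower bound given by Behrend's construction.

\end{document}
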